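\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,stmaryrd,a4wide,hyperref}

\def\Z{\mathbf{Z}} \def\Q{\mathbf{Q}} \def\R{\mathbf{R}} \def\C{\mathbf{C}}
\def\F{\mathbf{F}} \def\HH{\mathbf{H}} \def\Qbar{\overline{\Q}}
\def\SL{\mathrm{SL}} \def\PSL{\mathrm{PSL}} \def\PGL{\mathrm{PGL}}
\def\Aut{\mathrm{Aut}} \def\Htw{\widetilde{H}} \def\EE{\mathcal{E}}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}
\numberwithin{equation}{section}

\title{The sharp growth rate in the unbounded denominators theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the common denominator of the Fourier coefficients of index at most $X$ of a noncongruence modular form, taken over all cusps, is at least $16^{X-o(X)}$. The constant $16$ does not depend on the group, and it is best possible. This turns the unbounded denominators theorem of Calegari, Dimitrov and Tang into a sharp gap theorem. We also improve the known rate of growth at a single cusp. The proof uses the $2$-adic ramification of an involution, the positivity of the N\'eron--Tate height of a cuspidal divisor, and the P\'olya--Bertrandias rationality criterion.
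\end{abstract}

\maketitle
{\footnotesize\tableofcontents}

\section{Introduction}

Our main result is this:

\begin{theorem}[Sharp growth of the denominators]\label{main}
Let $f$ be a modular form of integral weight $k$ for a finite index subgroup of $\SL_2(\Z)$, holomorphic on $\HH$ and meromorphic at the cusps, with algebraic Fourier coefficients. Write
$$f|_k\gamma=\sum_{n\in\Q}a_n(\gamma)q^n,\qquad q=e^{2\pi i\tau},\quad \gamma\in\SL_2(\Z),$$
and let $D_f(X)$ be the least positive integer such that $D_f(X)a_n(\gamma)$ is an algebraic integer for all $n\le X$ and all $\gamma$. Then the limit
$$A(f):=\lim_{X\to\infty}D_f(X)^{1/X}$$
exists. If $A(f)<16$, then $f$ is modular for a congruence subgroup. There is a noncongruence form with $A(f)=16$.
\end{theorem}

Congruence forms have $A(f)=1$ by Shimura~\cite[Theorem~3.52]{Shi}, so $A(f)$ never lies strictly between $1$ and $16$. For instance, a form for which all the numbers $15^na_n(\gamma)$ are algebraic integers is congruence. The extremal example comes from the lambda function,
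\begin{equation}\label{lambda}
\lambda(\tau)=16q^{1/2}\prod_{n\ge1}\Big(\frac{1+q^n}{1+q^{n-1/2}}\Big)^8,\qquad
1-\lambda(\tau)=\prod_{n\ge1}\Big(\frac{1-q^{n-1/2}}{1+q^{n-1/2}}\Big)^8.
\end{equation}
It is the function $(\lambda/16)^{1/16}=q^{1/32}(1-\frac12q^{1/2}+\frac78q-\cdots)$ on the Fermat curve of degree $16$; see Example~\ref{fermat}.

That the denominators of a noncongruence form are unbounded is the conjecture originating with Atkin and Swinnerton-Dyer~\cite{ASD}. It was proved by Calegari, Dimitrov and Tang~\cite{CDT}, for each cusp separately. The closest quantitative work is due to Guo~\cite{Guo}. Define $A_\infty(f)$ like $A(f)$ but with $\gamma=1$ only, and let $N$ be the level of the group, meaning the least common multiple of its cusp widths. Guo proves $\log A_\infty(f)\gg_\varepsilon N^{-2-\varepsilon}$ for noncongruence $f$, and draws the analogy with Lehmer's problem. He also observes that the dilates $f(d\tau)$ rule out any bound at a single cusp which is independent of $N$. The use of the other cusps in Theorem~\ref{main} is therefore unavoidable. At a single cusp, our method reduces the loss $N^{\varepsilon}$ to less than any power of $\log N$.

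\begin{theorem}\label{single}
There is an absolute constant $C$ such that every noncongruence form $f$ as above, on a group of level $N$, satisfies
$$\log A_\infty(f)\ge N^{-2}\exp\big(-C\sqrt{\log\log 3N}\big).$$
\end{theorem}

Both proofs use the theorem of~\cite{CDT} as an input. Multiplying $f$ by $\eta^{-2k}$ changes neither $A(f)$, nor $A_\infty(f)$, nor the congruence property, and the new level divides $12N$. From now on we take $k=0$.

\subsection{An outline of the ideas}

\subsubsection{A symmetry which is trivial modulo $2$}
The number $A(f)$ is a product of inverse $p$-adic radii of convergence (\S\ref{radii}). Let $z=q^{1/N}$ be the parameter at a cusp of a Galois cover of the $j$-line. The substitution $z\mapsto-z$ is the identity modulo $2$, and so its influence persists $2$-adically well beyond the disc at the cusp. We weigh this gain against the loss caused by the denominators. Using such a congruence together with a capacity estimate is in the spirit of Dimitrov's proof of the Schinzel--Zassenhaus conjecture~\cite{Dim}.

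\subsubsection{Odd level}
For odd $N$ the substitution comes from a Hecke correspondence. The gain shows that certain traces are rational functions on $X_0(4)$, and this yields the missing relation in a presentation of $\PSL_2(\Z/N\Z)$ (\S\ref{odd}).

\subsubsection{Even level}
For even $N$ the substitution is an involution $g$ in the Galois group. We apply the Hodge index theorem to its divisor of fixed points (\S\ref{height}). This use of the index theorem follows Bost~\cite{Bos}, and the expression of heights of cuspidal divisors by scattering constants is due to K\"uhn~\cite{Kuh}. The new ingredient is a lower bound for the contribution of the prime $2$ which holds however wild the ramification is. It shows that $g$ has at most $74$ conjugates. In \S\ref{even} we deduce that a minimal counterexample would involve $\lambda^{1/16}$.

\begin{remark}[Notation]
We write $\Gamma(1)=\PSL_2(\Z)$ and regard $\Gamma(M)$ and $\Gamma_0(M)$ as subgroups of it. We set $T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $L=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$. For $\Gamma\subset\Gamma(1)$ of finite index, $X_\Gamma$ is the compact modular curve over $\Qbar$. A function on it is called \emph{regular} if its poles are cusps. Valuations $v\mid p$ of $\Qbar$ are normalized by $v(p)=1$, and $v$-adic curves are Berkovich curves over the completion of $\Qbar$.
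\end{remark}

\section{Radii of convergence}\label{radii}

\subsection{Denominators and discs at the cusps}

For a series $h=\sum a_nq^n$, put
$$\rho_v(h)=\max\Big(0,\ \limsup_{n\to\infty}\frac{-v(a_n)}{n}\Big),$$
so that $h$ converges for $v(q)>\rho_v(h)$. For a cusp $c$ of $X_\Gamma$, let $\rho_v(c)$ be the supremum of $\rho_v$ over the expansions at $c$ of all regular functions. This supremum is attained on any finite set of regular functions generating the function field over $\Qbar(j)$. Indeed, on a disc where the generators converge, every other regular function is meromorphic and integral over $\Qbar[j]$, and so has no pole other than $q=0$. Define
$$\rho_p(\Gamma)=\max_{c,\ v\mid p}\rho_v(c),\qquad A(\Gamma)=\prod_pp^{\rho_p(\Gamma)}.$$
The product is finite by Eisenstein's theorem. The number $\rho_p(\Gamma)$ is invariant under conjugation in $\Gamma(1)$, vanishes for congruence subgroups, and satisfies
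\begin{equation}\label{max}
\rho_p(\Gamma\cap\Gamma')=\max\big(\rho_p(\Gamma),\rho_p(\Gamma')\big).
\end{equation}
Thus $A(\Gamma)$ is unchanged on passing to the normal core or intersecting with a congruence subgroup, and it does not increase on enlarging $\Gamma$. We shall often use that
\begin{equation}\label{small}
A(\Gamma)<16\quad\Longrightarrow\quad\rho_p(\Gamma)<\frac{2p}{p-1}\le4\quad\text{for every }p.
\end{equation}

Since $1/j\in q+q^2\Z\llbracket q\rrbracket$, the disc $v(1/j)>0$ has coordinate $q$. If $c$ has width $w$ and $s\ge\rho_v(c)$, the expansions at $c$ identify the component of $\{v(1/j)>s\}$ through $c$ with an open disc with coordinate $q^{1/w}$.

We recall Wohlfahrt's theorem~\cite{Woh}: a congruence subgroup of level dividing $N$ contains $\Gamma(N)$. We use the unbounded denominators theorem in the following form.

\begin{theorem}[{\cite[Theorem~1.0.1 and Remark~6.3.1]{CDT}}]\label{cdt}
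If $X_\Gamma$ has a cusp $c$ with $\rho_v(c)=0$ for all $v$, then $\Gamma$ is a congruence subgroup.
\end{theorem}

To recover the hypothesis of~\cite{CDT}, choose a generator of the function field which is integral over $\Z[j]$. By the maximum principle, its coefficients at $c$ are algebraic integers.

\begin{lemma}\label{limit}
Let $h=\sum a_nq^n$ be the expansion of a regular function at a cusp. Then
$$\lim_{X\to\infty}\frac1X\max_{n\le X}\max(0,-v(a_n))=\rho_v(h).$$
\end{lemma}

\begin{proof}
The upper limit is clearly $\rho_v(h)$. Suppose that $s>0$ is rational, and that $v(a_n)\ge-sX_i$ for all $n\le X_i$ along some sequence $X_i\to\infty$. We must show that $\rho_v(h)\le s$.

Let $h_1=h,h_2,\dots,h_d$ be a basis of the $\Qbar$-span of the conjugates of $h$ over $\Qbar(j)$. Let $\mathcal D\in\Qbar[j][d/dj]$ have order $d$ and annihilate them. Put $P_i=\sum_{n\le X_i}a_nq^n$. The series $\mathcal DP_i=\mathcal D(P_i-h)$ vanishes to order $X_i-O(1)$, and its coefficients have valuation at least $-sX_i-O(1)$. Hence $\mathcal DP_i\to0$ on the punctured disc $v(q)>s$.

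Take a Galois modular curve which carries $h$ and covers $X(N)$, where $h$ is a series in $q^{1/N}$. Let $V$ be the component of $\{v(1/j)>s\}$ through our cusp. Remove from $V$ the cusps, the zeros of the Wronskian of the $h_l$, and the zeros of the leading coefficient of $\mathcal D$. The $P_i$ are functions on $V$. Variation of constants gives
$$P_i=\sum_lc_{il}h_l,\qquad dc_{il}=(\mathcal DP_i)\,\omega_l,$$
where the $c_{il}$ are quotients of Wronskians and the $\omega_l$ are fixed differentials on $V$.

The curve $V$ is a connected wide open, so its de Rham cohomology is finite dimensional~\cite[\S4]{Col}. By the open mapping theorem, $dc_{il}\to0$ implies that $c_{il}-b_{il}\to0$ for suitable constants $b_{il}$. Close to the cusp we have $P_i\to h$, so the $c_{il}$ converge there, and therefore the $b_{il}$ converge. Thus $P_i$ converges on $V$. In particular it converges uniformly on all but finitely many of the circles $v(q)=s'>s$, which gives $\rho_v(h)\le s$.
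\end{proof}

The coefficients of $f$ lie in a number field and are integral outside finitely many places. So the limits $A(f)$ and $A_\infty(f)$ exist, and if $\Gamma$ is the stabilizer of $f$ then
\begin{equation}\label{Af}
A(f)=A(\Gamma),\qquad \log A_\infty(f)=\sum_p\max_{v\mid p}\rho_v(f)\,\log p.
\end{equation}

\begin{example}\label{fermat}
Let $f=(\lambda/16)^{1/16}$. By~\eqref{lambda}, every $f|\gamma$ is a constant multiple of some $q^a\sqrt u$ with $u\in1+q^{1/2}\Z\llbracket q^{1/2}\rrbracket$. Put $q^{1/2}=4z$ and $\sqrt u=1-2w$. Then $w-w^2=(1-u)/4\in z\Z\llbracket z\rrbracket$, so $w\in\Z\llbracket z\rrbracket$. Hence $\rho_2\le4$, and $\rho_p=0$ for odd $p$. For $\gamma=1$ we have $(1-u)/4\equiv z$ and $w\equiv\sum z^{2^i}$ modulo $2$, so that $\rho_2=4$. Thus $A(f)=16$, and in particular $f$ is noncongruence.
\end{example}

\subsection{Conductors}\label{conductors}

Let $\Gamma$ be torsion free and fix $v\mid p$. Let $\Sigma$ be the skeleton of $X_\Gamma$ minus its cusps. It is a metric graph with an infinite leg for each cusp, and its complement in the punctured curve is a disjoint union of open discs. For $y\in\Sigma$ put $K(y)=2\,\mathrm{genus}(y)-2+\mathrm{valence}(y)$. Then
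\begin{equation}\label{euler}
K(y)\ge0,\qquad\sum_yK(y)=\tfrac16[\Gamma(1):\Gamma].
\end{equation}

Let $\pi:Y\to X_\Gamma$ be a finite cover, \'etale away from the cusps. Its \emph{conductor} $b(y)\ge0$ is defined by letting $p^{-b(y)}$ be the intrinsic generic radius of convergence at $y$ of the connection $\pi_*\mathcal O_Y$. Equivalently, $p^{-b(y)}$ is the relative radius of the largest generic open disc over which $Y$ splits. The conductor of a fibre product is the maximum of the two conductors. We need three standard facts.
\begin{enumerate}
\item[(i)] The function $b$ is continuous and piecewise linear on $\Sigma$, and the sum of its outgoing slopes at $y$ is at least $-K(y)$. In particular, it is convex on edges and legs. See \cite{PP} and \cite[Theorem~5.3.6]{Ked15}.
\item[(ii)] The $k$th Taylor coefficient of the connection has norm at most $p^{(b(y)+o(1))k}$ at $y$. By the maximum principle, the same bound holds on any residue disc, or affinoid with good reduction, which has boundary $y$ and over which $Y$ is \'etale. On such a set, parallel transport is defined between points at distance less than $p^{-b(y)}$. This is Dwork's transfer principle~\cite[Chapter~9]{Ked10}.
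\item[(iii)] Let $u$ be a unit on an annulus with coordinate $z$. If $v_y(zu'/u)<1$ at a point $y$ of its skeleton, then the cover $u^{1/p}$ has $b(y)=\frac p{p-1}-v_y(zu'/u)$. See \cite[Theorem~6.5.3]{Ked10}.
\end{enumerate}
Close to a cusp, $Y$ is a union of Kummer covers, so $b$ is constant there. This constant is at least $p/(p-1)$ if $p$ divides a ramification index. By convexity, $b$ is nonincreasing along each leg in the direction of the cusp.

On $X(M)$ with $M\ge3$, each cusp $c$ is the centre of a \emph{Tate disc} $|q^{1/M}|<1$. Let $\xi_c\in\Sigma$ be its boundary point. If $p\nmid M$, the curve has good reduction and all the $\xi_c$ are equal. If $p=2$ and $M\equiv2\bmod4$, there are three distinct points $\xi_c$, one for each cusp of $X(2)$ \cite[Theorem~13.7.6]{KM}.

\begin{lemma}\label{slope}
Let $\Gamma\subset\Gamma(M)$ with $M\ge3$, and let $b$ be the conductor of $X_\Gamma\to X(M)$. Let $\mathcal C$ be the set of cusps of $X(M)$, and $\mathcal U\subset\mathcal C$ the set of those over which the cover is unramified. Then
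$$\frac1{\#\mathcal C}\sum_{c\in\mathcal U}b(\xi_c)\le\frac{\rho_p(\Gamma)}6.$$
\end{lemma}

\begin{proof}
Take any $\rho>\rho_p(\Gamma)$, and let $-s_c\le0$ be the slope of $b$ at $\xi_c$ in the direction of $c$. Summing (i) over the part of $\Sigma$ outside the Tate discs gives $\sum s_c\le M\,\#\mathcal C/6$, by~\eqref{euler}. For $c\in\mathcal U$ the cover splits over $v(q)\ge\rho$, so $b$ vanishes at distance $\rho/M$ from $\xi_c$. Convexity gives $b(\xi_c)\le s_c\rho/M$.
\end{proof}

\subsection{Primes not dividing the level}

\begin{proposition}\label{good}
Let $M\ge3$ be prime to $p$, and let $\Gamma\subset\Gamma(M)$ have level $M$. If $\rho_p(\Gamma)<6$, then at every $v\mid p$ the cover $X_\Gamma\to X(M)$ has conductor zero at the point $\xi$ of good reduction. It therefore splits over every residue disc, and $\rho_p(\Gamma)=0$.
\end{proposition}

\begin{proof}
The cover is \'etale everywhere, and Lemma~\ref{slope} gives $b(\xi)<1$. Given any finite \'etale $Y\to X(M)$ whose conductor at $\xi$ is $b\in(0,1)$, we construct another of the same degree whose conductor lies in $(0,b/p]$. There are only finitely many \'etale covers of a given degree, so iterating this is absurd, and the proposition follows.

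The construction is the usual Frobenius pullback of a connection. Cover the smooth model of $X(M)$ over $\Z_p$ by formal affines with invertible \'etale coordinates $z_i$, and let $F_i$ be the lift of Frobenius with $z_i\mapsto z_i^p$. On overlaps the $F_i$ agree modulo $p$. Since $b<1$, parallel transport gives isomorphisms of covers $F_i^*Y\simeq F_l^*Y$ satisfying the cocycle condition. We obtain a finite \'etale cover $Y'\to X(M)$, which is algebraic by GAGA. Let $b'$ be its conductor at $\xi$.

The map $z\mapsto z^p$ sends a generic disc of radius $p^{-b/p}$ into one of radius $p^{-b}$. Hence $b'\le b/p$. If $b'=0$, then over a generic residue disc each component of $Y$ is either trivial or the cover $z^{1/p}$. The latter has conductor $p/(p-1)>b$. So all components are trivial, contradicting $b>0$.
\end{proof}

\section{Groups of odd level}\label{odd}

\begin{proposition}\label{oddlevel}
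If $\Gamma$ has odd level and $A(\Gamma)<16$, then $\Gamma$ is a congruence subgroup.
\end{proposition}

We may assume that $\Gamma$ is normal, has odd level $M\ge3$, and lies in $\Gamma(M)$. Put $Y=X_\Gamma$, and let $\varrho:\Gamma(1)\to G=\Gamma(1)/\Gamma$ be the projection. The translation $\iota(\tau)=\tau+M/2$ normalizes $\Gamma_0(4)$ and is congruent to the identity modulo $M$.

We use the P\'olya--Bertrandias criterion~\cite[Th\'eor\`eme~5.4.6]{Ami}. It concerns a Laurent series at $w=\infty$ over a number field, integral at almost all places. Suppose that at each place the series continues analytically to the complement of a bounded set. If the product of the transfinite diameters of these sets, weighted by the local degrees, is less than $1$, then the series is a rational function.

\subsection{Rationality of the traces}

\begin{lemma}\label{trace}
For regular functions $f_1,f_2$ on $Y$, the function
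$$\Phi(\tau)=\sum_{\gamma\in G}f_1(\gamma\tau)f_2(\gamma\iota\tau)$$
is invariant under $\Gamma_0(4)$.
\end{lemma}

\begin{proof}
As $T$ commutes with $\iota$, the function $\Phi$ is a Laurent series in $q$. It is therefore a Laurent series at $w=\infty$, where $w=1/\lambda(2\tau)$ is a coordinate on $X_0(4)$ with cusps $0,1,\infty$. It is algebraic over $\Q(w)$, with poles and branching only over these three points.

At an archimedean place, $\Phi$ thus continues to the complement of $[0,1]$, a set of transfinite diameter $1/4$. At a place over an odd prime $p$, it converges for $|w|>p^{\rho_p(\Gamma)}$. We claim that at a place over $2$ it continues to
$$\Omega=\{\,|w(w-1)|>|16|\,\},$$
whose complement has transfinite diameter $1/4$. The product of the diameters is then at most $A(\Gamma)/16<1$, and the criterion gives $\Phi\in\Qbar(w)$.

To prove the claim, let $X'$ be the curve of $\Gamma_0(4)\cap\Gamma(M)$ and $\pi:X'\to X(M)$ the projection. Let $\Omega'\subset X'$ be the preimage of $\Omega$. The reduction of $X'$ modulo $2$ has three components, one for each cusp of $X_0(4)$, and each of them passes through every supersingular point~\cite[Theorem~13.4.7]{KM}. The formula
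$$j=\frac{16(w^2+14w+1)^3}{w(w-1)^4}$$
shows that the non-supersingular locus $|j|\ge1$ consists of the three discs $|1/w|\le|16|$, $|w|\le|16|$ and $|w-1|\le|16|$. So $\Omega'$ is the set of points reducing to the component through $\infty$. On that component $\pi$ and $\pi\iota$ agree, since $\iota$ acts by $q^{1/M}\mapsto-q^{1/M}$. Hence $\pi(x)$ and $\pi\iota(x)$ lie in the same residue disc of $X(M)$ for all $x\in\Omega'$.

By~\eqref{small} and Proposition~\ref{good}, parallel transport in $Y$ is defined throughout each residue disc. It gives a $G$-equivariant analytic map $e:Y\times_{X(M)}\Omega'\to Y$ lying over $\pi\iota$. Near the cusp $\infty$ this map is $q^{1/M}\mapsto-q^{1/M}$. The trace of $f_1\cdot(f_2\circ e)$ under $G$ is the required continuation of $\Phi$ to $\Omega$.
\end{proof}

\subsection{Proof of Proposition~\ref{oddlevel}}
By linearity, Lemma~\ref{trace} holds for regular functions with complex coefficients. Fix $\tau$ such that $\tau$ and $\iota\tau$ have free $G$-orbits in $Y$. Choose $f_1$ and $f_2$ to restrict on these orbits to the indicator functions of $\tau$ and $\iota\tau$ respectively. The identity $\Phi(\sigma\tau)=\Phi(\tau)=1$ then says that
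$$\varrho(\iota\sigma\iota^{-1})=\varrho(\sigma)\qquad\text{for all }\sigma\in\Gamma_0(4).$$
Put $a=\varrho(T)^{(M+1)/2}$ and $b=\varrho(L)^{-2}$. The matrices $TL^{-2}$ and $T^{1/2}L^{-4}$ have trace zero, and
$$(T^{1/2}L^{-4})^2=T^{(1-M)/2}(\iota L^{-4}\iota^{-1})T^{(1+M)/2}L^{-4}.$$
Hence $(a^2b)^2=(ab^2)^2=1$. It follows that $u=aba$ satisfies $u^2=1$ and $ua^2u^{-1}=(ab^2a)^{-1}=b^2$. Since $a$ and $b$ have odd order, we get $uau^{-1}=b$, that is, $aba=bab$. Therefore $(ab)^3=u^2=1$. For a group of odd level, this relation is equivalent to the congruence property. This is Hsu's criterion~\cite[Theorem~3.1]{Hsu}, which rests on the Behr--Mennicke presentation of $\SL_2(\Z/M\Z)$. \qed

\section{The height of a cuspidal divisor}\label{height}

\subsection{Local energies}\label{energies}

Let $\Gamma$ be torsion free with all cusps of width $M$, and let $\Gamma\subset\Delta\subset\Gamma(1)$. Let $\mathcal C$ be the set of cusps of $X_\Gamma$, and $Z\subset\mathcal C$ the set of those which are $\Delta$-equivalent to $\infty$. Put $m=\#\mathcal C/\#Z$, and consider the divisor of degree zero
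$$D=Z-\tfrac1m\,\mathcal C=\sum_cn_c\,c,\qquad\text{for which}\quad\sum_c n_c^2=\big(1-\tfrac1m\big)\#Z.$$
At each cusp choose a local parameter $z_c$ with $(z_c^Mj)(c)=1$. Let $E$ be a number field over which all of this is defined. For each place $v$ of $E$, let $\mathcal G_v$ be the Green's function of $D$. It is harmonic away from the cusps, it is unique up to a constant, and
$$\mathcal G_v=-n_c\log|z_c|_v+\beta_{c,v}+o(1)\qquad\text{near }c.$$
Here $|\cdot|_v$ extends the usual absolute value on $\Q_v$. The sums $\sum_cn_c\beta_{c,v}$ are the local N\'eron self-pairings of $D$, and they add up to the negative of its N\'eron--Tate self-pairing~\cite[\S\S3--5]{Gro}. Hence
\begin{equation}\label{hodge}
\sum_v\frac{[E_v:\Q_v]}{[E:\Q]}\,\EE_v\le0,\qquad\text{where}\quad\EE_v:=\frac M{\#Z}\sum_cn_c\beta_{c,v}.
\end{equation}

\begin{lemma}\label{arch}
At every archimedean place,
$$\EE_v\ge-\frac{12\log m+3.7}m+\max\Big(0,\ \frac{2\pi^2}{M^2}-\frac{48}{mM}\Big).$$
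\end{lemma}

\begin{proof}
Galois conjugation gives data of the same kind with the same $M$ and $m$, so it is enough to treat the given embedding. Put $V=\pi m/3$; this is the covolume of $\Delta$ divided by the width of its cusp $\infty$. The Eisenstein series $E_\Delta(\tau,s)=\sum_{\Delta_\infty\backslash\Delta}\mathrm{Im}(\gamma\tau)^s$ has constant term $y^s+\varphi_\Delta(s)y^{1-s}$, where
$$\varphi_\Delta(s)=\frac1{V(s-1)}+\kappa_\Delta+O(s-1).$$
The function $\mathcal G_v$ is the value of $\frac{2\pi}M(E_\Delta-\frac1mE_{\Gamma(1)})$ at $s=1$. Its trace to $\Gamma(1)$ vanishes, so $\sum_c\beta_{c,v}=0$, and
$$\EE_v=2\pi\big(\kappa_\Delta-\kappa_{\Gamma(1)}/m\big).$$
The classical formula $\varphi_{\Gamma(1)}(s)=\sqrt\pi\,\Gamma(s-\frac12)\zeta(2s-1)/(\Gamma(s)\zeta(2s))$ gives $\frac\pi3\kappa_{\Gamma(1)}=0.9080\ldots$.

For $s>1$ and $y_0>0$, put
$$\psi(y)=\frac{\min(y,y_0)^s\max(y,y_0)^{1-s}}{2s-1},\qquad\Psi(\tau)=\sum_{\Delta_\infty\backslash\Delta}\psi(\mathrm{Im}\,\gamma\tau).$$
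The operator $-y^2(\partial_x^2+\partial_y^2)+s(s-1)$ sends $\Psi$ to the measure $dx$ on the closed horocycle $y=y_0$. Pair this identity with $\Psi$ and with $1$, drop the gradient term, and apply the Cauchy--Schwarz inequality. We find that the mean of $\Psi$ on the horocycle is at least $1/(Vs(s-1))$.

On the other hand, $\psi(y)\le y^sy_0^{1-s}/(2s-1)$, and the difference tends to $\max(0,y-y_0)$ as $s\to1$. We keep this difference only for the elements $T^aL^MT^{-a}\in\Gamma$ with $a\in\Z$. In the limit, their contribution to the mean is
$$\delta=\int_\R\max\Big(0,\frac{y_0}{M^2(x^2+y_0^2)}-y_0\Big)dx\ \ge\ \max\Big(0,\frac\pi{M^2}-\frac{4y_0}M\Big).$$
Therefore
$$y_0+\varphi_\Delta(s)y_0^{2-2s}\ge\frac{2s-1}{Vs(s-1)}+\delta+o(1),\qquad\text{and so}\qquad\kappa_\Delta\ge\frac{1+2\log y_0}V-y_0+\delta.$$
Now take $y_0=2/V$, and note that $6\,(1.9081-2\log(6/\pi))<3.7$.
\end{proof}

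For a piecewise linear function $\psi$ on a $v$-adic curve, locally constant away from a finite graph, we write $\|d\psi\|^2$ for the integral of the square of its slope.

\begin{lemma}\label{finite}
Let $v\mid p$, and let $\rho\ge\rho_v(c)$ for all $c\in Z$. Then $\EE_v\ge-(1-\frac1m)\rho\log p$.

Suppose moreover that $\psi$ is a nonconstant piecewise linear function which is locally constant on $\{v(1/j)>\rho\}$, equals $1$ on $Z$, and vanishes at the other cusps. Then
$$\frac{\EE_v}{\log p}\ge-\Big(1-\frac1m\Big)\rho+\Big(1-\frac1m\Big)^2\frac{M\,\#Z}{\|d\psi\|^2}.$$
\end{lemma}

\begin{proof}
Cut off the legs at $v(q)=\rho+M\Lambda$, with $\Lambda$ large, and move $D$ to the resulting end points. Put $\mathcal G=\mathcal G_v/\log p$. For every piecewise linear $\chi$, expanding $\|d(\mathcal G-\chi)\|^2\ge0$ gives
$$2\chi(D)-\|d\chi\|^2\le\mathcal G(D)=\Big(1-\frac1m\Big)\#Z\Big(\Lambda+\frac\rho M\Big)+\frac{\#Z}M\frac{\EE_v}{\log p}.$$
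Let $\chi_2=\frac1M\max(0,v(1/j)-\rho)$. Let $\chi_1$ agree with $\chi_2$ on the discs $v(q)>\rho$ around the cusps of $Z$, and vanish elsewhere. Then $\|d\chi_1\|^2=\langle d\chi_1,d\chi_2\rangle=\#Z\,\Lambda$. Since $\chi_2$ is pulled back along $j$, which has degree $M\,\#\mathcal C$, we have $\|d\chi_2\|^2=\#\mathcal C\,\Lambda$. Thus $\chi=\chi_1-\chi_2/m$ satisfies
$$\chi(D)=\|d\chi\|^2=\big(1-\tfrac1m\big)\#Z\,\Lambda,$$
and the first inequality follows. For the second, $d\psi$ is orthogonal to $d\chi$. Adding the best multiple of $\psi$ to $\chi$ therefore increases the left-hand side by $\psi(D)^2/\|d\psi\|^2$, where $\psi(D)=(1-\frac1m)\#Z$.
\end{proof}

\subsection{Involutions in residue characteristic two}

Let $\Gamma$ be normal and torsion free, let $G=\Gamma(1)/\Gamma$ and $Y=X_\Gamma$, and let $v\mid2$. For a point $y\in Y$ of type $2$ and an element $\gamma\in G$ fixing it, put
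$$\phi_\gamma(y)=\inf\{v_y(\gamma h-h):v_y(h)\ge0\}.$$
If $\gamma$ moves $y$, put $\phi_\gamma(y)=0$. For every $a\ge0$, the elements with $\phi_\gamma(y)>a$ form a subgroup. For $a=0$ this is the inertia group $I$ of $y$, which is a $2$-group because the value group is divisible.

\begin{lemma}\label{coset}
If $H'\subset H\subset I$ are subgroups with $[H:H']=2$, then $\sum_{\gamma\in H\smallsetminus H'}\phi_\gamma(y)\le1$.
\end{lemma}

\begin{proof}
Completed residue fields at points of type $2$ have no defect. So every extension between $\mathcal H(y)^I$ and $\mathcal H(y)$ has a purely inseparable residue extension of the same degree. That residue extension is simple, being an extension of function fields of curves over $\overline\F_2$. Hence the valuation rings are monogenic over one another, and Tate's proof of the formula for a quotient group~\cite[IV, \S1, Proposition~3]{Ser79} applies. It shows that our sum is the number $\phi_\sigma$ attached to the involution $\sigma$ of $\mathcal H(y)^{H'}$ over $\mathcal H(y)^H$. Finally, the identity $(\sigma-1)^2=-2(\sigma-1)$ forces $\phi_\sigma\le v(2)=1$.
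\end{proof}

Let $F$ be the continuous function on $[0,1]$ which vanishes on $[0,\frac1{16}]$ and has slopes
$$6,\ 10,\ 15,\ 21\qquad\text{on}\qquad[\tfrac1{16},\tfrac18],\ [\tfrac18,\tfrac14],\ [\tfrac14,\tfrac12],\ [\tfrac12,1].$$
Then $F(1)=127/8$. Put $\Theta(a)=\int_0^aF'(x)^2dx$.

\begin{lemma}\label{sum}
We have $\sum_\gamma\Theta(\phi_\gamma(y))\le583/2$, where the sum runs over all involutions $\gamma\in G$.
\end{lemma}

\begin{proof}
The sum is $\int_0^1\nu(a)F'(a)^2da$, where $\nu(a)$ counts the involutions with $\phi_\gamma(y)>a$. By Lemma~\ref{coset}, the $2$-group $\{\gamma:\phi_\gamma(y)>a\}$ has order less than $2/a$. Hence $\nu$ is at most $15,7,3,1$ on the four intervals above.

Two distinct involutions $\gamma,\gamma'\in I$ generate a dihedral group, and both lie outside its cyclic subgroup $\langle\gamma\gamma'\rangle$. So Lemma~\ref{coset} also gives $\phi_\gamma(y)+\phi_{\gamma'}(y)\le1$. Consequently there is an $r\in[0,\frac12]$ such that $\nu\le1$ on $[r,1-r]$ and $\nu=0$ on $[1-r,1]$. The resulting bound for the integral is linear in $r$ between the points $0,\frac1{16},\frac18,\frac14,\frac12$. Its values at these points are
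$$291.5,\qquad263.9375,\qquad267.875,\qquad287.75,\qquad290.\qedhere$$
\end{proof}

For an involution $g$, the function $\phi_g$ is the different function of $Y\to Y/g$, written additively. By Cohen, Temkin and Trushin~\cite{CTT}, it extends to a continuous piecewise linear function on the skeleton $\Sigma$. The next lemma is a case of their local Riemann--Hurwitz formula.

\begin{lemma}\label{laplace}
Suppose that all fixed points of $g$ on $Y(\Qbar)$ are cusps. At a point $y\in\Sigma$ of type $2$ with $\phi_g(y)>0$, the outgoing slopes of $\phi_g$ along $\Sigma$ add up to $-K(y)$.
\end{lemma}

\begin{proof}
Choose a scalar $\varpi$ of valuation $\phi_g(y)$. Then $(g-1)/\varpi$ reduces to a nonzero vector field $\partial$ on the residue curve at $y$. A direction not in $\Sigma$ is an open disc without cusps. If $z$ is a coordinate on it, then $gz-z$ has no zero there, so $\partial$ has order zero at the corresponding point. In a direction of $\Sigma$, with local coordinate $z$, we have $\phi_g=v(gz/z-1)$ near $y$. The slope in that direction is thus $\mathrm{ord}\,\partial-1$. The claim follows, since the orders of $\partial$ add up to $2-2\,\mathrm{genus}(y)$.
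\end{proof}

\subsection{The involution has few conjugates}

\begin{proposition}\label{few}
Let $\Gamma\subset\Gamma(3)$ be normal in $\Gamma(1)$, of even level $M$. Let $m$ be the number of conjugates of the image $g$ of $T^{M/2}$ in $G=\Gamma(1)/\Gamma$. If $A(\Gamma)<16$, then $m\le74$.
\end{proposition}

\begin{proof}
Assume that $m\ge75$. Since $T^{M/2}$ lies in the torsion free group $\Gamma(3)$, the fixed points of $g$ are cusps. They form the set $Z$ of \S\ref{energies} attached to the preimage $\Delta$ of the centralizer of $g$. The two meanings of $m$ agree, and $\#G=Mm\,\#Z$.

Let $v\mid2$, and extend $\psi=F(\phi_g)/F(1)$ to $Y$ by the retraction onto $\Sigma$. On the disc $v(q)>\rho_2(\Gamma)$ around a cusp of $Z$, the involution is $z\mapsto-z$, so $\psi=1$ there. The discs around the other cusps are moved by $g$, so $\psi=0$ on them. Integration by parts and Lemma~\ref{laplace} give
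$$\|dF(\phi_g)\|^2=\langle d\phi_g,d\Theta(\phi_g)\rangle=\sum_yK(y)\,\Theta(\phi_g(y)).$$
This number is the same for all $m$ conjugates of $g$. We average over them, and apply Lemma~\ref{sum} and~\eqref{euler}:
$$\|dF(\phi_g)\|^2\le\frac1m\cdot\frac{583}2\cdot\frac{\#G}6,\qquad\text{so that}\qquad\frac{M\,\#Z}{\|d\psi\|^2}\ge\frac{12}{583}\Big(\frac{127}8\Big)^2>5.187.$$
Insert Lemmas~\ref{arch} and~\ref{finite} into~\eqref{hodge}, using $\psi$ at the places over $2$. After division by $1-\frac1m$, we obtain
$$\log A(\Gamma)\ge5.187\Big(1-\frac1m\Big)\log2-\frac{12\log m+3.7}{m-1}.$$
The right-hand side increases with $m$, and exceeds $2.79$ at $m=75$. But $\log16<2.78$.
\end{proof}

\section{Groups of even level}\label{even}

\subsection{A minimal counterexample}

Suppose that some noncongruence $\Gamma$ has $A(\Gamma)<16$. Choose such a $\Gamma$ which is normal, with $G=\Gamma(1)/\Gamma$ as small as possible, and let $\varrho:\Gamma(1)\to G$ be the projection. Every proper quotient of $G$ is a congruence quotient. Hence $G$ has a unique minimal normal subgroup $S$, since otherwise it would embed in a product of two proper quotients.

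By Proposition~\ref{oddlevel}, the order $N$ of $t=\varrho(T)$ is even. By Wohlfahrt's theorem, $G/S$ is a quotient of $\Gamma(1)/\Gamma(N)$. As $\Gamma$ is noncongruence, it follows that $\varrho(\Gamma(N'))=S$ for every multiple $N'$ of $N$. Put
$$g=t^{N/2},\qquad n=[S:C_S(g)].$$
We apply Proposition~\ref{few} to $\Gamma\cap\Gamma(3N)$. Let $\Delta\subset\Gamma(1)$ be the centralizer of $T^{3N/2}$ modulo this group, and put $\overline\Delta=\Delta\Gamma(3N)$. An element commuting with $T^{3N/2}$ modulo $\Gamma(3N)$ has even lower left entry. Therefore
\begin{equation}\label{n24}
T\in\overline\Delta\subset\Gamma_0(2),\qquad[\Gamma(1):\overline\Delta]\cdot n\le74,\qquad n\le24.
\end{equation}

\subsection{The non-abelian case}

\begin{proposition}\label{nonabelian}
The group $S$ is abelian.
\end{proposition}

\begin{proof}
Otherwise $S$ is a product of isomorphic non-abelian simple groups, and $G\subset\Aut(S)$. If $g$ exchanged two factors we would have $n\ge60$, and if it acted nontrivially on two factors we would have $n\ge25$. So $g$ centralizes every factor except one, say $S_0$, and $n=[S_0:C_{S_0}(g)]$.

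A non-abelian simple group with a proper subgroup of index at most $24$ is an alternating group, a group $\PSL_2(\F_r)$ with $r\le23$, one of $\PSL_3(\F_3)$ and $\PSL_3(\F_4)$, or a Mathieu group~\cite[Appendix~B]{DM}. The centralizers of their involutory automorphisms~\cite{Atlas} leave two possibilities:
\begin{enumerate}
\item[(a)] $S_0$ is $A_5$, $A_6$ or $A_7$, and $g$ acts as a transposition (up to $\Aut(S_0)$). Here $n=10$, $15$ or $21$.
\item[(b)] $S_0$ is $A_5$ or $\PSL_2(\F_7)$, and $g$ acts as an inner automorphism. Here $n=15$ or $21$.
\end{enumerate}
Let $\Gamma^*\supset\overline\Delta$ be the preimage of the normalizer of $S_0$. Let $\alpha:\Gamma^*\to\Aut(S_0)$ be its action, whose image contains $S_0$. By~\eqref{n24}, either $\overline\Delta=\Gamma_0(2)$, or $\overline\Delta=\Gamma_0(4)$ and $n=10$. So $\Gamma^*$ is $\Gamma(1)$, $\Gamma_0(2)$ or $\Gamma_0(4)$.

\smallskip
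\emph{Suppose first that $\Gamma^*\ne\Gamma(1)$.} The element $\varrho(L^{N/2})$ is the conjugate of $g$ by an element which moves $S_0$, and so it centralizes $S_0$. In particular $L^{N/2}\in\Gamma^*\subset\Gamma_0(2)$, so $4\mid N$ and $g$ acts on $S_0$ as a square. We are therefore in case (b), and $\Gamma^*=\Gamma_0(2)$.

The element $\alpha(T)$ of $S_5$ or $\PGL_2(\F_7)$ has order $4$ or $8$, and this order is the $2$-part of $N$. The order of $\alpha(L^2)$ divides $N/4$, so it is not divisible by $4$. It is also greater than $2$, because $\Gamma_0(2)$ is generated by $L^2$ and an involution. Hence it has an odd prime factor $p$.

Pull back the cover of $X_0(2)$ defined by $\alpha$ to $X(8)$. It is unramified at one third of the cusps, and its ramification indices at the others are divisible by $p$. Its conductor at the point of good reduction is thus at least $p/(p-1)$. Lemma~\ref{slope} gives $\rho_p(\Gamma)\ge2p/(p-1)$, contrary to~\eqref{small}.

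\smallskip
\emph{Suppose now that $\Gamma^*=\Gamma(1)$,} so that $G\subset\Aut(S_0)$. We have $N\ge8$, as the triangle groups $(2,3,N)$ with $N=2,4,6$ are solvable. Since $t$ centralizes $g$, only two cases remain. Either $G=S_7$ and $t$ has cycle type $(5,2)$, or $G=\PGL_2(\F_7)$ and $t$ is an $8$-cycle on $\mathbf P^1(\F_7)$. In both cases, the Riemann--Hurwitz formula shows that the cover of degree $7$ or $8$ has genus zero, and determines its ramification.

In degree $7$, we put the cusps at $x=\infty$ and $x=0$. Comparing the derivatives of $j$ and $j-1728$ leaves one solution up to scaling $x$. It is an example of~\cite{ASD}:
$$\kappa j=\frac{(x+125)(x^2+5x-1280)^3}{x^2},\qquad\kappa=7^7.$$
Take any $v\mid7$, and set $x_1=0$, $x_2=-125$ and $w=5$.

In degree $8$, we may write
$$\kappa j=(x^2-a)^3(x^2+8x+c),\qquad\kappa(j-1728)=R^2U,$$
with $R$ and $U$ monic of degrees $3$ and $2$. The coefficient $8$ is a normalization; it cannot be zero, because the action is primitive. Differentiating gives $R=x^3+7x^2+\frac14(3c-a)x-a$ and $2R'U+RU'=8(x^2-a)^2$. Hence $U=x^2-6x+d$, and
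$$11c=392-27a,\quad11d=189-14a,\quad a^2+50a-343=0,\quad1728\kappa=-a^2(ac+d).$$
Choose $v\mid7$ with $v(a)=3$. Then $v(c)=2$, $v(d)=1$ and $v(\kappa)=7$. Set $x_1=\sqrt a$, let $x_2$ be the unit root of $x^2+8x+c$, and set $w=8$.

In both cases $x^w\sim\kappa/q$ at the cusp $x=\infty$, and $v(x_1-x_2)=0$. The functions $x-x_1$ and $x-x_2$ have no zeros on the disc $v(q)>\rho_7(\Gamma)$ around this cusp. So both have valuation $(7-v(q))/w$ throughout the disc. As their difference is a unit, $\rho_7(\Gamma)\ge7$. This again contradicts~\eqref{small}.
\end{proof}

\subsection{Cyclic covers with small denominators}

Let $p$ be a prime and $M\ge3$. We consider two situations:
$$e=1\ \text{ and }\ p\nmid M,\qquad\text{or}\qquad e=p=2\ \text{ and }\ M\equiv2\bmod4.$$
A class $x\in H^1(\Gamma(M),\F_p)$ defines a cover $u^{1/p}$ of $X(M)$, where the divisor of $u$ is divisible by $p$ away from the cusps. On a Tate disc with coordinate $z=q^{1/M}$, the function $u$ equals $z^\epsilon u_0$ up to a $p$th power, where $u_0$ is an integral power series with constant term $1$. In particular $\rho_\ell(\ker x)=0$ for $\ell\ne p$. So by~\eqref{max}, the classes with $A(\ker x)<16$ form a $\Gamma(1)$-stable subspace $\mathcal X$. Let $\mathcal P\subset\mathcal X$ consist of the classes which are unramified at all cusps.

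\begin{lemma}\label{eisenstein}
The group $\Gamma(e)$ acts trivially on $\mathcal X/\mathcal P$.
\end{lemma}

\begin{proof}
Fix $v\mid p$ and one of the points $\xi=\xi_c$. It is fixed by $\Gamma(e)$. Let $h$ be the number of Tate discs with boundary $\xi$. By symmetry and~\eqref{euler}, we have $K(\xi)\le Mh/6$.

For $x\in\mathcal X$, scale $u$ to be a unit at $\xi$, and put $\omega_x=d\bar u/\bar u$ on the residue curve. The map $x\mapsto\omega_x$ is linear and $\Gamma(e)$-equivariant. The form $\omega_x$ has at most simple poles, all in directions of $\Sigma$. It is therefore a section of a line bundle $\mathcal L$ of degree $K(\xi)$. At a cusp,
$$\omega_x=\Big(\epsilon+\frac{z\bar u_0'}{\bar u_0}\Big)\frac{dz}z,$$
so its residue vanishes exactly when $x$ is unramified there.

Let $l$ be the order of vanishing of $z\bar u_0'/\bar u_0$, and suppose that it is finite. By \S\ref{conductors}(iii), the conductor of $u_0^{1/p}$ at $v(z)=s$ is $\frac p{p-1}-ls$ for small $s>0$. This conductor is convex in $s$, and vanishes for $s>\rho_p(\ker x)/M$. By~\eqref{small}, we get $l>M/2$.

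The Wronskian of two forms $\omega_x$ and $\omega_{x'}$ is thus a section of $\mathcal L^{3}$ vanishing to order greater than $M/2$ at $h$ points. Since $\deg\mathcal L^3\le Mh/2$, it is zero. So if $\omega_x\ne0$, then $\omega_{x'}=r^p\omega_x$ for some function $r$. The Cartier operator fixes both forms, whence $r^p=r$. All the $\omega_x$ therefore lie on one $\F_p$-line, on which $\Gamma(e)$ acts by a character.

For $p=2$ this character is trivial. For odd $p$, either all residues vanish, or the character is trivial on the stabilizer of a cusp and hence on $\Gamma(1)$. In every case $\omega_{\gamma x-x}$ has no residues at the cusps, for $\gamma\in\Gamma(e)$. This holds for each $\xi$, so $\gamma x-x\in\mathcal P$.
\end{proof}

\begin{lemma}\label{cuspidal}
If $e=1$, then $\mathcal P=0$. If $e=2$, then an element $\sigma$ of order $3$ in $\Gamma(M/2)/\Gamma(M)\simeq S_3$ acts trivially on $\mathcal P$.
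\end{lemma}

\begin{proof}
By Theorem~\ref{cdt} and Wohlfahrt's theorem, a class in $\mathcal P$ is zero if it splits over the Tate disc at $\infty$ for all $v\mid p$. For $e=1$, Proposition~\ref{good} shows that every class in $\mathcal P$ does so.

Let $e=2$ and $v\mid2$. Let $\mathcal Q\subset\mathcal P$ be the kernel of $1+\sigma+\sigma^2$; we must show that $\mathcal Q=0$. It is a direct sum of copies of the two-dimensional irreducible representation of $S_3$, so it is spanned by vectors fixed by involutions. Let $b_1(x),b_2(x),b_3(x)$ be the conductors of $x$ at the three points $\xi_c$. Lemma~\ref{slope} and~\eqref{small} give
$$b_1(x)+b_2(x)+b_3(x)<2.$$
If $x\in\mathcal Q$ is fixed by the involution exchanging the last two points, then $b_2(x)=b_3(x)<1$. Since $x=\sigma x+\sigma^2x$, also $b_1(x)\le\max(b_2(x),b_3(x))<1$. It follows that $b_i(x)<1$ for all $i$ and all $x\in\mathcal Q$.

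On the Tate disc at $\infty$, the involution $T^{M/2}$ acts by $z\mapsto-z$, and so moves each point by less than $|2|$. By \S\ref{conductors}(ii), parallel transport identifies the covers $x$ and $T^{M/2}x$ over the whole disc. Their difference splits there, and is therefore zero. Thus an involution acts trivially on $\mathcal Q$, which forces $\mathcal Q=0$.
\end{proof}

Following~\cite[\S4.5]{CDT}, put $\Htw=\varinjlim_{N'}H^1(\Gamma(N'),\F_p)$. Inflation and restriction give a $\Gamma(1)$-equivariant exact sequence
\begin{equation}\label{infres}
H^1(\Gamma(M),\F_p)\longrightarrow\Htw^{\Gamma(M)}\longrightarrow H^2(K_p,\F_p),
\end{equation}
where $K_p$ is the factor at $p$ of the congruence completion of $\Gamma(M)$. The factors at $\ell\ne p$ do not contribute. Each is either a pro-$\ell$ group or $\SL_2(\Z_\ell)$, and $H^i(\SL_2(\Z_\ell),\F_p)=0$ for $i=1,2$ by \cite[\S4.5]{CDT}.

\begin{lemma}\label{weber}
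Let $p=2$. Every nonzero element of $\Htw^{\Gamma(2)}$ is represented by a class $x$ with $A(\ker x)=16$.
\end{lemma}

\begin{proof}
The sequence~\eqref{infres} also holds for $M=2$. In this case $K_2$ is the group of matrices in $\SL_2(\Z_2)$ which are congruent to $1$ modulo $2$ and have diagonal entries $1\bmod4$. It is a torsion free analytic pro-$2$ group of dimension $3$, topologically generated by $T^2$ and $L^2$. By Poincar\'e duality~\cite{Laz,Ser65}, we have $\dim H^2(K_2,\F_2)=\dim H^1(K_2,\F_2)\le2$. The first map in~\eqref{infres} is zero, because $\sqrt\lambda$ and $\sqrt{1-\lambda}$ are congruence. So $\Htw^{\Gamma(2)}$ has at most three nonzero elements.

The eighth roots of $\lambda$, $1-\lambda$ and $\lambda/(\lambda-1)$ are congruence. Their sixteenth roots thus define three classes in $\Htw^{\Gamma(2)}$, which are conjugate under $\Gamma(1)$ and have sum zero. By Example~\ref{fermat}, each has $A=16$. They are therefore nonzero, and so distinct.
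\end{proof}

\subsection{Proof of Theorem~\ref{main}}

In view of~\eqref{Af} and Example~\ref{fermat}, it remains to rule out the minimal counterexample. By Proposition~\ref{nonabelian}, the group $S$ is an irreducible representation of $\SL_2(\Z/N\Z)$ over some $\F_p$. Since $\varrho(\Gamma(N'))=S$ for all multiples $N'$ of $N$, its dual $W$ embeds in $\Htw$. By~\eqref{max}, every class $x$ representing an element of $W$ has $A(\ker x)<16$.

\begin{lemma}\label{twice}
Suppose that $\Gamma(M)$ acts trivially on $W$, with $M$ and $e$ as above. Then $\Gamma(e)$ acts trivially on $W$.
\end{lemma}

\begin{proof}
The group $\Gamma(e)$ acts on $K_p$ by inner automorphisms, so it acts trivially on $H^2(K_p,\F_p)$. Let $\gamma,\gamma'\in\Gamma(e)$. By~\eqref{infres}, $(\gamma-1)W$ lies in the image of $\mathcal X$. By Lemma~\ref{eisenstein}, $(\gamma'-1)(\gamma-1)W$ lies in the image of $\mathcal P$. If this image meets $W$ trivially, then the normal subgroup $\Gamma(e)$ has a nonzero fixed vector in $W$, and we conclude by irreducibility.

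By Lemma~\ref{cuspidal}, this settles the case $e=1$. It also settles the case $e=2$, unless $\sigma$ has a nonzero fixed vector in $W$. If it has, then the normal subgroup $\langle\sigma\rangle$ acts trivially. So $\Gamma(M/2)$ acts through a normal $2$-group, hence trivially, and we are back in the case $e=1$.
\end{proof}

\emph{Suppose that $p=2$.} The kernel of $\SL_2(\Z_2)\to\SL_2(\F_2)$ is a normal pro-$2$ subgroup, so it acts trivially on $W$. Lemma~\ref{twice} with $e=2$ gives $W\subset\Htw^{\Gamma(2)}$. This contradicts Lemma~\ref{weber}.

\smallskip
\emph{Suppose that $p$ is odd.} Let $S^-$ be the $(-1)$-eigenspace of $g$ on $S$, so that $\#S^-=n\le24$.

We first check that $S^-\ne0$. Otherwise $S$ is central in the normal closure $H$ of $g$, which contains $S$. Now $H/S$ is a quotient of the normal closure of $T^{N/2}$ in $\SL_2(\Z/N\Z)$, and so it is a $2$-group or $S_3$. Central extensions of such groups by groups of odd order split. Thus $H\simeq S\times H/S$, which is impossible for a group generated by involutions.

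Next we check that $\SL_2(\Z_p)$ acts trivially on $S$. The involution $g$ acts through $\SL_2(\Z_2)$, so $S^-$ is stable under $\SL_2(\Z_\ell)$ for all odd $\ell$. If $\SL_2(\Z_p)$ acts nontrivially, then by Clifford's theorem $S^-$ is a sum of nontrivial irreducible representations of it. These have dimension at least $2$. As $\#S^-\le24$, we must have $p=3$, and $S^-$ is the standard representation of $\SL_2(\F_3)$.

By Schur's lemma, the perfect groups $\SL_2(\Z_\ell)$ with $\ell\ge5$ then act trivially on $S^-$, while $T\in\SL_2(\Z_2)$ acts by a sign. Since its $(N/2)$th power acts by $-1$, the integer $N/2$ is odd. So $\SL_2(\Z_2)$ acts through $\SL_2(\F_2)$. It follows that $-1\in\SL_2(\Z)$ acts on $S^-$ by $-1$, which is absurd for a representation of $\PSL_2(\Z)$.

Hence $\Gamma(M)$ acts trivially on $W$ for some $M\ge3$ prime to $p$. By Lemma~\ref{twice}, $\Gamma(1)$ acts trivially on $W$. This contradicts $S^-\ne0$, and Theorem~\ref{main} is proved. \qed

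\section{The expansion at a single cusp}

\subsection{Proof of Theorem~\ref{single}}

We use the dilates of $f$, as in \cite[\S4.3]{CDT} and~\cite{Guo}, but we detect their independence by their radii of convergence. Recall that $f$ now has weight $0$ and level dividing $12N$. Let $r\ge1$ and $M=6^r\cdot12N$. For $d\mid6^r$, the function $f_d(\tau)=f(d\tau)$ has level dividing $M$ \cite[Lemma~4.1.7]{CDT}. Let $\Gamma\subset\Gamma(M)$ be the common stabilizer of the $f_d$. All its cusps have width $M$. Since $\rho_v(f_d)=\rho_v(f)/d$, its cusp $\infty$ has $\rho_v(\infty)=\rho_v(f)$ for every $v$.

By Theorem~\ref{cdt}, some $v$ has $\rho_v(f)>0$. Consider the field generated by the functions on $X(M)$ and the $f_{d'}$ with $d'>d$. Every regular function in it has $\rho_v$ strictly smaller than $\rho_v(f_d)$, so $f_d$ does not belong to it. Hence $[\Gamma(M):\Gamma]\ge2^{(r+1)^2}$, and $X_\Gamma$ has $m\gg2^{r^2}M^2$ cusps.

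Now apply~\eqref{hodge} with $\Delta=\Gamma$. Lemma~\ref{arch}, the first part of Lemma~\ref{finite}, and~\eqref{Af} give
$$\log A_\infty(f)\ge\frac{2\pi^2}{M^2}-O\Big(\frac{\log m}m\Big)\ge\frac1{M^2}\Big(2\pi^2-O\Big(\frac{r^2+\log N}{2^{r^2}}\Big)\Big),$$
with absolute implied constants. Take $r=\lceil C_0\sqrt{\log\log3N}\,\rceil$ for a sufficiently large absolute constant $C_0$. The right-hand side is then at least $M^{-2}$, which proves the theorem. \qed

\subsection{Some remaining questions}

Theorem~\ref{single} falls short of the bound $\log A_\infty(f)\gg N^{-1}$ proposed by Guo~\cite{Guo}, and we do not know the true exponent at a single cusp. It would also be interesting to know the next value of $A(f)$ after $16$, and whether Theorem~\ref{main} extends to the vector-valued forms of~\cite[\S7]{CDT} with infinite monodromy. Our proof uses the finiteness of the monodromy group in an essential way, notably in Proposition~\ref{good} and Lemma~\ref{sum}.

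\end{document}
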